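\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{situ}[theo]{Situation}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\def\Q{\mathbf Q}\def\R{\mathbf R}\def\C{\mathbf C}\def\Z{\mathbf Z}\def\P{\mathbf P}
\def\Qb{\overline{\mathbf Q}}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cO{\mathcal O}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cU{\mathcal U}
\def\hh{\mathsf h}\let\eps\varepsilon
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Height inequalities on varieties fibred over an abelian variety}
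\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

This article studies the heights of algebraic points on a variety fibred over an abelian variety. We ask which inequalities they satisfy when the image of the point lies in a subgroup of finite rank, or close to one, and the degree of the point is not bounded.

Let $Y$ be a smooth projective variety over a number field $F$, with canonical bundle $\omega_Y$ and an ample height $h$. Let $D$ be a normal crossings divisor and $S$ a finite set of places. Vojta's main conjecture \cite{V87} is the inequality
\[
m_S(D,y)+h_{\omega_Y}(y)\le \eps h(y)+O(1) \tag{$*$}
\]
for the points $y\in Y(F)$ outside a proper closed subset. Its two classical cases are Schmidt's subspace theorem \cite{Sch} and the theorems of Faltings on abelian varieties \cite{F91,F94}. Each has an extension to points of unbounded degree in which no discriminant appears, and which the conjecture does not predict. For projective space this is the absolute subspace theorem \cite{ES}. For subvarieties of abelian varieties it is the Mordell--Lang theorem for groups of finite rank \cite{Hi} and for points close to such groups \cite{Po,Re}.

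One would like a statement covering both situations, in which the projective space moves with the point of the abelian variety. The theorem on moving targets \cite{RV97} does not provide it, since it requires the height of the targets to be negligible. Coefficients of large height can be handled when they are power sums \cite{CZ}. Over an abelian variety, a blow-up already leads to Silverman's problem on greatest common divisors \cite{Si}. That problem is treated in \cite{Bl} for rational points of abelian surfaces, and in \cite{Ga} over function fields. According to \cite{Bl}, two proofs of Vojta's conjecture for points of bounded degree were announced in December 2026. We do not use them. They would account for the cases of $(*)$ obtained below for rational points, but they do not concern points of unbounded degree.

\medskip

We prove such a statement here. Let $\pi:Y\to A$ be a projective bundle over an abelian variety. Let $D_1,\dots,D_q$ be divisors which cut out hyperplanes in general position on the generic fibre, and let $\Gamma\subset A(\Qb)$ be a subgroup of finite rank. We show that \emph{all algebraic points} $y$ outside a proper closed subset satisfy
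\[
\sum_{v\in S}\sum_{j=1}^q\lambda_{D_j,v}(y)+h_{\omega_Y}(y)
\le \eps h(y)+c\bigl(1+d_\Gamma(\pi y)\bigr). \tag{$**$}
\]
Here $d_\Gamma$ is the square of the N\'eron--Tate distance to $\Gamma$. The term $\lambda_{D,v}$ measures how close all the conjugates of $y$ are to $D$, as in the absolute subspace theorem. For rational points and $\Gamma=A(F)$, this is $(*)$.

The inequality comes from a subspace theorem for an arbitrary fibration over $A$ and an arbitrary coherent sheaf of linear forms (Theorem~\ref{main}). In \S\,\ref{examples} we also apply it to flag bundles and to the symmetric powers of a curve $C$ of genus $g$. In the latter case it says that if $P_1+\dots+P_d\in\Gamma$, and $(P_1,\dots,P_d)$ avoids a proper closed subset of $C^d$, then
\[
|P_1+\dots+P_d|^2\le\Bigl(\frac{d-g+1}{g}+\eps\Bigr)\bigl(|P_1|^2+\dots+|P_d|^2\bigr)+O(1).
\]
Mumford's inequality \cite{Mu} gives the constant $(d+g-1)/g$.

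Our results have two limitations. They are ineffective, and we obtain $(**)$ only when each hyperplane is defined over the function field of $A$.

The proof uses the line bundles of Vojta \cite{V91} and the product theorem of Faltings \cite{F91}, as does \cite{Bl}. The fibres are treated by the method of Faltings and W\"ustholz \cite{FW}. The main difficulty is that a semistable sheaf of degree zero on $A$ need not have any positivity in the usual sense. On a high power of $A$, however, Vojta's bundle is very positive in every direction but the diagonal one, and in that direction the curvature of the sheaf averages to zero. We turn this into a count of sections in \S\,\ref{morse}, borrowing from Demailly \cite{D11} the idea of evaluating a Morse integral by the law of large numbers. The usual induction on subvarieties is replaced by a passage to an ultrapower, in the spirit of \cite{RR}.

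\section*{Notation and conventions}

Varieties are integral, and are defined over $\Qb$ unless another field is named. Line bundles are written additively, and we keep the same letter for a bundle on $A$ and its pull-back. We put $\P(\cV)=\operatorname{Proj}\operatorname{Sym}\cV$.

Let $\Omega$ be the set of absolute values of $\Qb$ extending the usual ones of $\Q$. It carries the measure for which the set $\Omega_v$ above a place $v$ of a number field $F$ has mass $p_v=[F_v:\Q_v]/[F:\Q]$. The Weil height is $h(a_0:\dots:a_l)=\int\log\max_j|a_j|_w\,dw$. The height of a polynomial is that of its vector of coefficients.

Line bundles on projective varieties carry adelic metrics. These give heights $h_N$ and, for an effective Cartier divisor $D$, functions $\lambda_{D,w}=-\log\|1_D\|_w$. We put
\[
\lambda_{D,v}(y)=p_v\min_{w\in\Omega_v}\lambda_{D,w}(y).
\]
If $D$ and $y$ are defined over $F$, then $\sum_{v\in S}\lambda_{D,v}(y)=m_S(D,y)+O(1)$.

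Throughout, $A$ is an abelian variety embedded by a symmetric very ample bundle $L$, and $|x|^2$ is the corresponding N\'eron--Tate height. We put $d_\Gamma(x)=\inf_{\gamma\in\Gamma}|x-\gamma|^2$.

\section{Auxiliary sections}

\subsection{Small numbers}

\begin{situ}
Fix real numbers $T_n\ge1$ tending to infinity and a non-principal ultrafilter $\cU$ on $\mathbf N$. Limits in $n$ are taken along $\cU$, and ``almost all $n$'' refers to $\cU$.

In the ultrapower $\Qb^{\cU}$, let $K$ be the set of elements $(a_n)$ with $\lim h(a_n)/T_n<\infty$, and let $k$ be the subset where this limit is zero. The standard bounds for heights of sums, products and roots show that $\Qb\subset k\subset K$ are algebraically closed fields.
\end{situ}

A sequence of points $y_n$ of height $O(T_n)$ on a variety $Y$ defines a point $y\in Y(K)$. Its \emph{locus} is the smallest closed subvariety $W\subset Y_k$ containing it. The function field of $W$ is $k(y)\subset K$.

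Any finite collection of objects over $k$ spreads out over an affine variety $\mathcal B$ with $\cO(\mathcal B)\subset k$. This inclusion gives points $\tau_n\in\mathcal B(\Qb)$, and every dense open subset of $\mathcal B$ contains almost all of them. Specialization at $\tau_n$ is denoted by a subscript $n$. Thus, for almost all $n$, the scheme $W_n$ is a variety containing $y_n$, and the $W_n$ are fibres of one flat family.

\begin{lemm}\label{indep}
Let $u_1,\dots,u_e\in K$ be algebraically independent over $k$, and let $c\ge1$. There is $\kappa>0$ such that, for almost all $n$, no nonzero polynomial of degree at most $c$ and height at most $\kappa T_n$ vanishes at $(u_{1,n},\dots,u_{e,n})$.
\end{lemm}

\begin{proof}
Otherwise choose, for almost all $n$, a polynomial of degree at most $c$ vanishing there whose height is within $1$ of the infimum. Scale it so that one coefficient is $1$. These polynomials define a nonzero relation over $k$.
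\end{proof}

\subsection{Monomials}

We recall two known results. Consider a power series in $m$ blocks of variables, and positive integers $t_1,\dots,t_m$. The \emph{index} of the series with respect to $(t_i)$ is the least value of $\sum_i|\beta_i|/t_i$ over the exponents $(\beta_1,\dots,\beta_m)$ which occur in it.

\begin{theo}[Product theorem, {\cite[\S3]{F91}, \cite{Ev}}]\label{product}
Given $m\ge2$, $e\ge1$ and $\sigma>0$, there is a constant $c$ with the following property. Let $\Pi\ne0$ be a polynomial over $\Qb$ in $m$ blocks of $e$ variables, of degree at most $d_i$ in the $i$th block, where $d_i\ge c\,d_{i+1}$. Suppose that its index at $(a_1,\dots,a_m)$ with respect to $(d_i)$ exceeds $\sigma$. Then some $a_i$ is a zero of a nonzero polynomial of degree at most $c$ and height at most $c\,(h(\Pi)+d_1+\dots+d_m)/d_i$.
\end{theo}

The references give a proper subvariety containing $a_i$ with bounds of this form. The polynomial is obtained from its Chow form.

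\begin{theo}[Absolute Siegel lemma, {\cite[Lemme 4.7]{DP}}]\label{siegel}
A subspace of $\Qb^{\,l}$ of dimension $r\ge1$ and logarithmic Euclidean height $H$ contains a nonzero vector of height at most $H/r+\frac12\log r+1$.
\end{theo}

\begin{situ}\label{data}
Let $z\in(K^\times)^l$, with locus $Z\subset\mathbf G_m^l$ of dimension $e$. Fix $m\ge2$ and $C\ge1$. We consider the following data.
\begin{enumerate}
\item Indices $n_1,\dots,n_m$, positive integers $t_1,\dots,t_m$ and a real number $T$, with $T\le t_iT_{n_i}\le2T$. Put $\mathbf Z=\prod Z_{n_i}$ and $\mathbf z=(z_{n_i})_i$.
\item At most $C$ sets $\cM_0,\cM_1,\dots$ of Laurent monomials in the coordinates of $\mathbf Z$, whose exponents in the $i$th block have absolute value at most $Ct_i$. Put $|\cM_\nu|_w=\max_{\mathfrak m\in\cM_\nu}|\mathfrak m(\mathbf z)|_w$.
\item At most $C$ rational functions $\theta_0=1,\theta_1,\dots$ on $\mathbf Z$, regular and nonzero at $\mathbf z$, such that $h(\theta_a(\mathbf p))\le C\sum t_i(1+h(p_i))$ for $\mathbf p$ in a dense open subset.
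\end{enumerate}
Consider the functions $\Psi$ on $\mathbf Z$ such that every $\theta_a\Psi$ lies in the span of every $\cM_\nu$. We assume that they form a space of dimension at least $C^{-1}\prod t_i^e$.
\end{situ}

\begin{prop}\label{key}
For every $\eps>0$ there are $U\in\cU$ and $\rho>0$ such that all data as above with $n_i\in U$ and $t_i\ge\rho\,t_{i+1}$ satisfy
\[
\int\max_a\log|\theta_a(\mathbf z)|_w\,dw\le\int\min_\nu\log|\cM_\nu|_w\,dw+\eps T .
\]
\end{prop}

\begin{proof}
Implied constants depend only on $z$, $m$ and $C$. After adjoining the inverses of the coordinates, we may assume that $Z$ is closed in an affine space and that all exponents are non-negative. Choose linear forms $u=(u_1,\dots,u_e)$ with integer coefficients such that $u:Z\to\mathbf A^e$ is finite. Let $P_j(u,X)\in k[u][X]$ be the monic minimal polynomial of the coordinate $z_j$.

Let $\eta_n\ge1$ bound the heights of the coefficients of the $P_{j,n}$, with $\eta_n/T_n\to0$, and put $\eta=\sum t_i\eta_{n_i}$. By shrinking $U$ we can make $\eta/T$ as small as we wish.

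The equations $P_{j,n}=0$ have three consequences. First, the monomials under consideration span a space of dimension $\ll\prod t_i^e$. Second, the coordinates on $Z_n$ grow at most like a fixed power of $u$. Third, where $|u|_w\le1$, they are bounded by numbers $b_{n,w}\ge1$ with $\int\log b_{n,w}\,dw\ll\eta_n$. In particular, the points of $Z_n$ at which $u_1,\dots,u_e$ are roots of unity have height $\ll\eta_n$. These points are Zariski dense.

\emph{Construction of a function.} Extract from each $\cM_\nu$ a basis of its span. Let $\Psi_{a,\nu}$ be a combination of this basis with unknown coefficients, and impose the equations $\Psi_{a,\nu}=\theta_a\Psi_{0,0}$. There are $\ll\prod t_i^e$ unknowns, and the solution space has dimension $\gg\prod t_i^e$.

It is enough to impose the equations at the points just described, within a dense open subset. Each resulting linear equation has height $\ll\eta$. Hence the solution space has height $\ll\eta\prod t_i^e$. By Theorem~\ref{siegel} it contains a vector $\mathbf c\ne0$ with $h(\mathbf c)\ll\eta$. The function $\Psi=\Psi_{0,0}$ is then nonzero.

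\emph{Its index.} Let $\Pi$ be the norm of $\Psi$ under the finite map $\mathbf Z\to(\mathbf A^e)^m$, whose degree is $\ll1$. It is a nonzero polynomial, divisible by $\Psi$ in $\cO(\mathbf Z)$. Its general value is the product of the values of $\Psi$ on a fibre, so its degree in the $i$th block is $\ll t_i$. Bounding its coefficients by its supremum on the unit polydisc at each place gives $h(\Pi)\ll\eta$.

Fix $\sigma>0$. Since $\eta/t_i\le(\eta/T)T_{n_i}$, Theorem~\ref{product} and Lemma~\ref{indep} provide $\rho$ and $U$ for which $\Pi$ has index at most $\sigma$ at $u(\mathbf z)$ with respect to $(t_i)$. (If $e=0$, then $\Pi$ is a nonzero constant.) As $\partial_XP_j(u,z_j)\ne0$ for all $j$, the functions $u'=u-u(z_n)$ are local parameters of $Z_n$ at $z_n$ for almost all $n$. The expansion of $\Psi$ in these parameters therefore has index at most $\sigma$.

Order the exponents by $\sum|\beta_i|/t_i$ and then lexicographically. Let $\gamma\,u'^\beta$ be the first nonzero term of $\Psi$. The first nonzero term of $\Psi_{a,\nu}$ is then $\theta_a(\mathbf z)\gamma\,u'^\beta$.

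\emph{Local estimates.} Write the expansion of the $j$th coordinate at $z_n$ as $z_{j,n}(1+f)$. After division by $z_{j,n}\,\partial_XP_{j,n}(u(z_n),z_{j,n})$, its equation reads $f=Q(u',f)$. Every monomial of $Q$ is divisible by $f^2$ or by a component of $u'$, and the coefficients of $Q$ have height $\ll T_n$.

Let $B_{n,w}\ge1$ bound, for all $j$, the maximum of the absolute values of these coefficients if $w$ is finite, and their sum if $w$ is infinite. We may take $\int\log B_{n,w}\,dw\ll T_n$. Give power series the corresponding submultiplicative norm for the radius $B_{n,w}^{-2}$. The map $f\mapsto Q(u',f)$ preserves the ball $\|f\|\le B_{n,w}^{-1}$, and its iterates starting from $0$ converge formally to $f$. So $\|f\|\le1$.

It follows that, for all $a$ and $\nu$,
\[
|\theta_a(\mathbf z)\gamma|_w\le A_w\,\|\mathbf c\|_w\,|\cM_\nu|_w\prod_iB_{n_i,w}^{2|\beta_i|},
\]
where $A_w=1$ at finite places and $\log A_w\ll\sum t_i$ at infinite ones. Take the maximum over $a$ and the minimum over $\nu$, and integrate the logarithms. The product formula eliminates $\gamma$. We obtain the required inequality with an error
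\[
\ll\eta+\sum_i|\beta_i|T_{n_i}\le\eta+2\sigma T .
\]
The implied constant does not depend on $\sigma$. It remains to choose $\sigma$, and then $U$, small enough.
\end{proof}

\subsection{Vojta bundles}

\begin{situ}\label{sit}
Let $\pi:Y\to A$ be a morphism from a projective variety, let $y\in Y(K)$ and put $x=\pi(y)$. Assume that $x_n/\sqrt{T_n}$ converges to a vector $\xi\in A(\Qb)\otimes\R$ for the norm $|\cdot|$.

Let $W$ and $X=\pi(W)$ be the loci of $y$ and $x$. For a $\Q$-line bundle $G$ on $Y$, put $\hh(G)=\lim h_G(y_n)/T_n$. Thus $\hh(L)=|\xi|^2$.
\end{situ}

\begin{defi}
A \emph{configuration} consists of indices $n_1,\dots,n_m$, a real number $s$ and an integer $t$. We put
\[
s_i=\lceil s/\sqrt{T_{n_i}}\,\rceil,\quad t_i=ts_i^2,\quad T=ts^2,\quad
\mathbf W=\prod W_{n_i},\quad \mathbf X=\prod X_{n_i}.
\]
Configurations are always chosen after all other parameters, in the following order. The $n_i$ are taken in a sufficiently small member of $\cU$, with the ratios $T_{n_{i+1}}/T_{n_i}$ sufficiently large. Then $s$ is taken sufficiently large, and finally $t$ sufficiently large and divisible.

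We write $o(1)$ for a quantity which these choices make arbitrarily small. Implied constants never depend on the configuration. In particular $t_iT_{n_i}=(1+o(1))T$ and $|s_ix_{n_i}/s-\xi|=o(1)$.
\end{defi}

\begin{cons}\label{cons}
On $A^m$, with indices taken modulo $m$, put
\[
\cP=\sum_i(s_ix_i-s_{i+1}x_{i+1})^*L,\qquad
\cP^+=\sum_i(s_ix_i+s_{i+1}x_{i+1})^*L .
\]
Then $\cP+\cP^+\simeq4\sum s_i^2L_i$, where a subscript $i$ denotes pull-back from the $i$th factor. Let $G$ be a $\Q$-line bundle on $Y$, and let $M\geq1$ be an integer such that $G+4ML$ is ample. Our sections will be those of $t\cN$ on $\mathbf W$, where
\[
\cN=M\cP+\sum_is_i^2G_i .
\]

Embed $Y$ by sections of a multiple $q(G+4ML)$, none of which vanishes at $y$. Let $(1:z_1:\dots:z_l)$ be the coordinates. Let $\cM_0$ be the set of monomials of degree at most $t_i/q$ in the coordinates of the $i$th factor.

For each choice $J$ of $m$ homogeneous coordinates of $A$, their pull-backs under the maps $s_ix_i+s_{i+1}x_{i+1}$ have as product a section $X_J$ of $\cP^+$. If $\Phi\in H^0(\mathbf W,t\cN)$, then $\Phi X_J^{tM}$ is a section of $\sum t_i(G+4ML)_i$. Dehomogenizing gives a function $\Phi_J$, which lies in the span of $\cM_0$ because $t$ is large.
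\end{cons}

\begin{rema}\label{homog}
Give $L$ its translation invariant curvature form. The curvature of $\cP$ is the hermitian form $\sum|s_iu_i-s_{i+1}u_{i+1}|^2$ on $(\Lie A)^m$. On a tangent space to a product of $m$ varieties of dimension $e$, the substitution $u_i\mapsto s_iu_i$ reduces the curvature forms of $\cP$ and of $\sum s_i^2G_i$ to the case where all $s_i=1$. So the signatures of their combinations do not depend on the $s_i$, and their products of top degree are proportional to $\prod s_i^{2e}$.
\end{rema}

\begin{prop}\label{aux}
Let $\Sigma$ be a finite subset of $k(y)^\times$. For each configuration, suppose given boundedly many sets $\cM_\nu$, including $\cM_0$, of monomials in the $z_j$ and the elements of $\Sigma$, with exponents $O(t_i)$ in the $i$th block. Suppose that the sections $\Phi$ for which every $\Phi_J$ lies in the span of every $\cM_\nu$ form a space of dimension $\gg\prod t_i^{\dim W}$. Then
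\[
0\le\int\max_\nu\log\frac{|\cM_0|_w}{|\cM_\nu|_w}\,dw\le\bigl(m\,\hh(G)+o(1)\bigr)T .
\]
\end{prop}

\begin{proof}
Keep only those $J$ for which $X_J$ does not vanish at $(x_{n_i})_i$, and fix one of them, $J_0$. Apply Proposition~\ref{key} to the point whose coordinates are the $z_j$ and the elements of $\Sigma$, with $\theta_J=(X_J/X_{J_0})^{tM}$. The map $\Phi\mapsto\Phi_{J_0}$ is injective and $\theta_J\Phi_{J_0}=\Phi_J$. The bound required in~\ref{data}(3) holds because the N\'eron--Tate height is quadratic. Finally,
\begin{align*}
\int\max_J\log|\theta_J|_w\,dw&=tM\sum_ih(s_ix_{n_i}+s_{i+1}x_{n_{i+1}})
=\bigl(4mM|\xi|^2+o(1)\bigr)T,\\
\int\log|\cM_0|_w\,dw&=\bigl(m\,\hh(G)+4mM|\xi|^2+o(1)\bigr)T .\qedhere
\end{align*}
\end{proof}

\section{Fibrations}

\subsection{The base}

We keep Situation~\ref{sit}. The two propositions of this subsection are versions with moving subvarieties of the theorems of \cite{F91,F94}, and rest on the same counts of sections.

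\begin{prop}\label{coset}
The locus $X$ is a translate of $B_k$ for an abelian subvariety $B\subset A$, and $\xi\in B(\Qb)\otimes\R$.
\end{prop}

\begin{proof}
Every algebraic subgroup of $A_k$ is defined over $\Qb$. Dividing by the stabilizer of $X$, we may assume that this stabilizer is trivial. We must then show that $\xi=0$, which means that $x\in A(k)$, or again that $X$ is a point.

Suppose that $b=\dim X>0$. The tangent spaces of $X$, translated to the origin, have as intersection the Lie algebra of the stabilizer, which is zero. So for large $m$ the map $(x_i-x_{i+1})_i$ is generically finite on $X^m$. By Remark~\ref{homog} and flatness, we have on $\mathbf X$
\[
\cP^{mb}=a\prod s_i^{2b},\qquad \cP^{mb-1}\cdot\sum s_i^2L_i=a'\prod s_i^{2b},
\]
with $a>0$ and $a'$ independent of the configuration.

For nef bundles $P,Q$ on a projective variety of dimension $e$, Siu's inequality \cite[2.2.15]{La} states that $P-Q$ has volume at least $P^e-eP^{e-1}Q$. Take $Y=A$, $G=-L$ and $M>mba'/a$. Then $h^0(\mathbf X,t\cN)\gg\prod t_i^b$. Proposition~\ref{aux}, with the single set $\cM_0$, gives $-|\xi|^2\ge0$. This contradicts $b>0$.
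\end{proof}

From now on $b=\dim B$ and $R=k(x)$. Let $\Lambda$ be the matrix of the quadratic form $\sum(u_i-u_{i+1})^2$ on $\R^m$. Its kernel is the diagonal. For rational $\lambda>0$, Riemann--Roch on the abelian variety $\mathbf X$ gives
\[
\chi(\lambda):=h^0\Bigl(\mathbf X,\;tM\cP+\lambda\sum t_iL_i\Bigr)
=\chi_0^m\det(\lambda+M\Lambda)^b\prod t_i^b,
\]
where $\chi_0=(L^b\cdot B)/b!$. As $M\to\infty$, the determinant is asymptotic to $\lambda M^{m-1}$ times the product of the nonzero eigenvalues of $\Lambda$.

\begin{prop}\label{prox}
Let $f\in R^\times$ and let $v$ be a place of $\Q$. The functions $w\mapsto T_n^{-1}\log|f_n|_w$ tend to $0$ in measure on $\Omega_v$.
\end{prop}

\begin{proof}
For $f\in k^\times$ this is Markov's inequality. We may therefore assume $b\ge1$. Choose homogeneous coordinates on $A$ which do not vanish at $x$. It is enough to prove the assertion for $|P_n(x_n)|_w/\|x_n\|_w^{a}$, where $P$ is a form of degree $a$ over $k$ not vanishing on $X$. The upper bound follows from the case of constants.

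Suppose that the lower bound fails. After renumbering the coordinates, there are $\kappa,\theta>0$ and, for almost all $n$, subsets $E_n\subset\Omega_v$ of measure at least $\theta$ with the following property. On $E_n$, the affine coordinates of $x_n$ have absolute value at most $1$, and the dehomogenization $f$ of $P$ satisfies $|f_n|_w\le e^{-\kappa T_n}$.

Take $m\ge2b/\theta$, $Y=A$ and $G=\delta L$, with $\delta\in(0,1)$ rational. Use a Veronese embedding in~\ref{cons}. Then $\cM_0$ consists of the monomials in the affine coordinates of degree at most $d_i=(\delta+4M)t_i$ in the $i$th block.

For each set $I$ of $b+1$ indices, let $\cM_I$ consist of the products $f_i^{t_i}\mathfrak m$, where $i\in I$ and $\mathfrak m\in\cM_0$ has degree at most $d_i-at_i$ in the $i$th block. The Hilbert polynomial of $X_n$ is $\chi_0d^b$. So the span of $\cM_I$ has codimension
\[
\chi_0^m\prod_{i\in I}\bigl(d_i^b-(d_i-at_i)^b\bigr)\prod_{i\notin I}d_i^b
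\ll M^{b(m-1)-1}\prod t_i^b
\]
in the span of $\cM_0$, with a constant independent of $M$. On the other hand $h^0(\mathbf X,t\cN)=\chi(\delta)$ has order $\delta^bM^{b(m-1)}\prod t_i^b$. The number of pairs $(I,J)$ does not depend on $M$, so Proposition~\ref{aux} applies for large $M$.

The set of $w$ belonging to at least $b+1$ of the $E_{n_i}$ has measure at least $\theta-b/m\ge\theta/2$. For such a $w$, some $I$ satisfies $|\cM_I|_w\le e^{-\kappa T}|\cM_0|_w$. Hence $\kappa\theta/2\le m\delta|\xi|^2$, which is false for small $\delta$.
\end{proof}

\begin{rema}\label{metric}
The same conclusion holds for $\log\|\tau(x_n)\|_w$, where $\tau$ is a rational section of a line bundle on $A$, regular and nonzero at $x$. Indeed, up to a bounded term, this is a difference of two maxima of functions of the form $\log|f_n|_w$.
\end{rema}

\subsection{Morse inequalities}\label{morse}

We have $\NS(X)=\NS(B)$, and by Poincar\'e's reducibility theorem every class in $\NS(X)_\Q$ comes from a $\Q$-line bundle on $A$.

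\begin{situ}\label{proj}
In Situation~\ref{sit}, take $Y=A\times\P^l$ and $N=\cO(1)$. Let $d$ and $\Delta$ be the dimension and the degree of the generic fibre of $W\to X$. The sheaf $\cW_t=\pi_*\cO_W(t)$ has rank $r_t\sim\Delta t^d/d!$.

Choose a $\Q$-line bundle $\bar N$ on $A$ whose class on $X$ is
\[
\frac{\pi_*(N^{d+1}\cdot W)}{(d+1)\Delta}.
\]
By Grothendieck--Riemann--Roch, $c_1(\cW_t)/(tr_t)$ tends to this class in $\NS(X)_\R$.
\end{situ}

We use Demailly's inequality \cite{D85}. If a hermitian line bundle $E$ on a compact complex manifold of dimension $e$ has Chern form $\Xi$, then
\[
h^0(tE)\ge\frac{t^e}{e!}\int_{\{\le1\}}\Xi^e-o(t^e).
\]
The integral is taken over the set where $\Xi$ has at most one negative eigenvalue. For a hermitian matrix $Q$, we write $\det_1Q=\det Q$ if $Q$ has at most one negative eigenvalue, and $\det_1Q=0$ otherwise. This is a continuous function of $Q$.

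\begin{prop}\label{count}
Let $\delta>0$ be rational and $G=N-\bar N+\delta L$. If $m$ is large enough, and then $M$ is large enough, we have
\[
h^0(\mathbf W,t\cN)\ge\tfrac12\,\chi(\delta)\prod_ir_{t_i}.
\]
\end{prop}

\begin{proof}
The case $b=0$ is clear. Spread $W$ out to a flat family with integral fibres over a smooth variety $\mathcal B$. After shrinking $\mathcal B$, the family has a simultaneous resolution and every fibre maps onto a translate of $B$.

We first work with the resolution $\widetilde W$ of a single complex fibre. Let $\Theta$ be the Fubini--Study form minus the invariant form of $\bar N$, pulled back to $\widetilde W$. Let $\Theta_L$ be the invariant form of $L$. On a dense Zariski open subset, $\widetilde W$ is smooth over its image in $A$ and $\Theta$ is positive on the fibres. At a point $p$ of this subset, restrict $\Theta$ to the orthogonal complement of the fibre. This gives a hermitian form $c(p)$ on $\Lie B$, which we regard as a matrix by means of $\Theta_L$. Since the Fubini--Study form is semipositive, $c\ge-C_0$ for a constant $C_0\geq 0$.

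Let $\nu$ be the probability measure proportional to $\Theta^d\wedge\Theta_L^b$. If $\varphi$ is an invariant form of type $(b-j,b-j)$ on $B$, then
\[
\Theta^{d+j}\wedge\varphi=\binom{d+j}{j}\,\Theta_{\rm fibre}^d\wedge c^j\wedge\varphi .
\]
The left side is smooth on $\widetilde W$. So all the minors of $c$ are $\nu$-integrable. For $j=1$ its integral vanishes, by the definition of $\bar N$. Thus $\int c\,d\nu=0$.

Now let $p_1,\dots,p_m$ be independent points with law $\nu$, and put
\[
Q=M\Lambda\otimes1_b+\operatorname{diag}\bigl(c(p_i)+\delta\bigr),\qquad
\bar c=\frac1m\sum_ic(p_i).
\]
When all $s_i=1$, the curvature of $\cN$ on $\widetilde W^m$ is the orthogonal sum of $Q$ and of a positive form on the fibres. By Remark~\ref{homog}, the main term of Demailly's inequality for $t\cN$ is
\[
(\Delta\chi_0/d!)^m\prod t_i^{b+d}\;\mathbf E(\det\nolimits_1Q).
\]
Its ratio to $\chi(\delta)\prod r_{t_i}$ therefore tends, as $t\to\infty$, to
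\[
I(m,M)=\mathbf E(\det\nolimits_1Q)\big/\det(\delta+M\Lambda)^b .
\]

Let $M\to\infty$. Then $b(m-1)$ eigenvalues of $Q$ are asymptotic to the nonzero eigenvalues of $M\Lambda\otimes1_b$, and the others tend to those of $\bar c+\delta$. Moreover $\det Q$ is a polynomial in $M$ of degree at most $b(m-1)$ with integrable coefficients. By dominated convergence,
\[
\lim_{M\to\infty}I(m,M)=\delta^{-b}\,\mathbf E\bigl(\det\nolimits_1(\bar c+\delta)\bigr).
\]

Next let $m\to\infty$. By the law of large numbers, $\bar c\to0$ almost surely. Put $C_1=2C_0+\delta$, so that $|\det(\bar c+\delta)|\le\det(\bar c+C_1)$. Expand the last determinant as the mean of $m^b$ mixed discriminants of the matrices $c(p_i)+C_1$. Those with distinct indices have expectation $C_1^b$. The other $O(m^{b-1})$ have bounded expectation, because the minors of $c$ are integrable. So $\mathbf E\det(\bar c+C_1)\to C_1^b$, and by Scheff\'e's lemma $\det(\bar c+C_1)$ converges in $L^1$. Hence $\mathbf E\det_1(\bar c+\delta)\to\delta^b$. We conclude that $I(m,M)>3/4$ for $m$ and $M$ as in the statement.

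Finally, let the $m$ fibres vary independently. The normalized Morse integral is independent of the $s_i$ and continuous on $\mathcal B(\C)^m$. It therefore exceeds $3/4$ at some point which is generic over $\Qb$. At that point the required inequality holds for large divisible $t$, since passing to a resolution does not change the leading term of $h^0$. By upper semicontinuity it holds at every point of $\mathcal B^m$, and in particular for $\mathbf W$.
\end{proof}

\subsection{Filtered sheaves}

Fix a number field $F$ and a finite set $S$ of its places. A class in $\NS(X)=\NS(B)$ defines a N\'eron--Tate quadratic form on $B(\Qb)\otimes\R$. Evaluating it at $\xi$ gives a linear form $\alpha:\NS(X)_\R\to\R$. It is non-negative on effective divisors, because these are nef. For a $\Q$-line bundle $E$ on $A$ we have $\alpha(E|_X)=\hh(E)$.

\begin{defi}
A \emph{filtered sheaf} is a torsion-free coherent sheaf $\cE$ on $X$ together with, for each $v\in S$, a decreasing filtration of its generic fibre $\cE_R$ indexed by real numbers. Its \emph{slope} is
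\[
\mu(\cE)=\frac1{\operatorname{rk}\cE}\Bigl(\alpha(c_1(\cE))+\sum_{v\in S}p_v\sum_jc_{v,j}\Bigr),
\]
where the $c_{v,j}$ are the weights of a basis adapted to the filtration at $v$. Saturated subsheaves, torsion-free quotients and tensor products modulo torsion carry the induced filtrations. We write $\mu_{\min}(\cE)$ for the infimum of the slopes of the nonzero quotients.
\end{defi}

\begin{theo}[Chen--Moriwaki]\label{slopes}
A nonzero filtered sheaf $\cE$ has a largest saturated subsheaf $\cE_1$ of maximal slope, and $\mu_{\min}(\cE_1)=\mu(\cE_1)\ge\mu(\cE)$. Moreover $\mu_{\min}(\cE^{\otimes t})\ge t\,\mu_{\min}(\cE)$ for all $t\ge1$.
\end{theo}

This is \cite[\S4.3 and Corollary 5.6.2]{CM}, applied to the following proper adelic curve with discrete $\sigma$-algebra. Its field is $R$. Its places are the prime divisors $E$ of $X$, with mass $\alpha(E)$, and one copy of the trivial absolute value with mass $p_v$ for each $v\in S$. The error term of the corollary vanishes because there is no archimedean place.

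\begin{situ}\label{filt}
In Situation~\ref{proj}, let the point of $\P^l(K)$ be $(y_0:\dots:y_l)$, with $y_0=1$ and all $y_j\ne0$. Let $\cE$ be a filtered sheaf with weights in an interval $[0,c_0]$. Let $\phi:\cE_R\to K$ be an $R$-linear map which sends $\cE$ onto the $\cO_X$-module generated by the $y_j$.

Let $\rho_n$ be functions on $\Omega$ such that $\rho_n(w)\ge\|y_n\|_w:=\max_j|y_{j,n}|_w$ and such that
\[
\hh_\rho=\lim T_n^{-1}\int\log\rho_n(w)\,dw
\]
is finite. For every $v\in S$, every $f\in\cE_R$ of weight at least $c$ at $v$, and every $\kappa>0$, we assume that
\[
|\phi(f)_n|_w\le e^{(\kappa-c)T_n}\rho_n(w)
\]
on $\Omega_v$, outside a set whose measure tends to $0$.
\end{situ}

\begin{prop}\label{slope}
In this situation, $\mu_{\min}(\cE)\le\hh_\rho$.
\end{prop}

\begin{proof}
For large $t$, the sheaf $\cW_t$ is generated by the monomials of degree $t$ in the $y_j$. It is thus a quotient of $\cE^{\otimes t}$, and we give it the quotient filtrations.

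\emph{Standard monomials.} Fix $v\in S$ and a basis $f_1,\dots,f_r$ of $\cE_R$ adapted to the filtration at $v$. Order the monomials in the $f_j$ first by degree, then by declaring that a smaller weight gives a larger monomial, and then lexicographically. Take a monic Gr\"obner basis of the ideal of homogeneous relations over $R$ among the $\phi(f_j)$.

Reduction by this basis never lowers the weight. So the standard monomials $\mathfrak b$ of degree $t$ give a basis of $(\cW_t)_R$ adapted to the filtration. Let $e_v(t)$ be the mean of the numbers $\wt(\mathfrak b)/t$. Theorem~\ref{slopes} gives
\[
\alpha(\bar N)+\sum_vp_ve_v(t)\ge\mu_{\min}(\cE)-o(1)\qquad(t\to\infty). \tag{1}
\]

On the finitely many monomials occurring in the Gr\"obner basis, the order is induced by a grading by non-negative integers. Each reduction lowers this grading, so a monomial of degree $t$ reaches its normal form after $O(t)$ rounds of reductions. Hence there are an integer $C$ and a finite set $\Sigma_0\subset R^\times$ with the following property, for every $v$. Each monomial of degree $t$ in the $y_j$ is a combination, with integer coefficients, of standard monomials multiplied by at most $Ct$ elements of $\Sigma_0$.

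This uses only finitely many identities, so it remains true on $W_n$ for almost all $n$. The $r_t$ standard monomials still form a basis there for large $t$, because the rank is unchanged. Let $E$ be an effective divisor on $X$ bounding the poles of the elements of $\Sigma_0$. The coefficient of a given standard monomial then defines a morphism $\cW_t\to\cO_X(CtE)$, and likewise after specialization.

\emph{Choice of the sections.} Fix a rational $\delta>0$ and put $G=N-\bar N+\delta L$. Choose an integer $\lambda\geq 1$ such that $\lambda L-(\delta L-\bar N+CE)$ is ample on $X$. It depends on neither $m$ nor $M$.

For each $v$, expand a section $\Phi$ of $t\cN$ in the products $\mathfrak b_1\cdots\mathfrak b_m$ of standard monomials of degrees $t_1,\dots,t_m$. Each coefficient is a section on $\mathbf X$ of
\[
tM\cP+\sum_it_i(\delta L-\bar N+CE_{n_i})_i .
\]
It therefore lies in a space of dimension at most $\chi(\lambda)$. For large $M$ we have $\chi(\lambda)\le2(\lambda/\delta)^b\chi(\delta)$.

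We require, for every $v\in S$, that the coefficient vanish whenever
\[
\sum_i\wt(\mathfrak b_i)/t_i<\sum_ie_v(t_i)-m\delta .
\]
By Chebyshev's inequality, this concerns a proportion at most $c_0^2/(m\delta^2)$ of the $\prod r_{t_i}$ products. Choose $m$, and then $M$, so large that Proposition~\ref{count} applies and $2|S|(\lambda/\delta)^bc_0^2/(m\delta^2)\le1/4$. The sections satisfying our requirement then form a space of dimension at least
\[
\tfrac14\chi(\delta)\prod r_{t_i}\gg\prod t_i^{b+d}.
\]

\emph{Choice of the monomials.} In Construction~\ref{cons}, take as coordinates the products of the monomials of degree $q$ in the $y_j$ with coordinates $x'_0=1,x'_1,\dots$ for the very ample bundle $q(\delta L-\bar N+4ML)$ on $A$. Let $\Sigma_1\subset R^\times$ consist of $\Sigma_0$ and the $x'_a$.

For $v\in S$ and $I\subset\{1,\dots,m\}$, define $\cM_{v,I}$ as follows. In a block $i\notin I$, its monomials are those of $\cM_0$. In a block $i\in I$, they are standard monomials $\mathfrak b_i$ of degree $t_i$ multiplied by at most $(C+1)t_i$ elements of $\Sigma_1$. They are subject to the condition
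\[
\sum_{i\in I}\wt(\mathfrak b_i)/t_i\ge\sum_{i=1}^me_v(t_i)-m\delta-(m-|I|)c_0 . \tag{2}
\]

Each $\Phi_J$ lies in the span of $\cM_{v,I}$. To see this, write it in terms of $\cM_0$, reduce the blocks $i\in I$ to normal form, and group the terms according to $(\mathfrak b_i)_{i\in I}$. If this family violates (2), then all its completions by standard monomials in the other blocks have coefficient zero in $\Phi$. The corresponding group of terms is therefore the zero function.

\emph{The estimate.} Put $\beta_n(w)=T_n^{-1}\log(\rho_n(w)/\|y_n\|_w)\ge0$. Its integral over $\Omega$ tends to $\hh_\rho-\hh(N)$.

Let $\kappa>0$. For $w\in\Omega_v$, let $I(w)$ be the set of indices $i$ such that, for $n=n_i$, the inequality of~\ref{filt} holds at $w$ for the chosen basis, and $|\sigma_n|_w\le e^{\kappa T_n}$ for all $\sigma\in\Sigma_1$. By hypothesis and Proposition~\ref{prox},
\[
\int_{\Omega_v}(m-|I(w)|)\,dw=o(1).
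\]
The $i$th block of $\cM_0$ has size at least $\|y_{n_i}\|_w^{t_i}$. So (2) gives
\begin{multline*}
\frac1T\log\frac{|\cM_0|_w}{|\cM_{v,I(w)}|_w}\ge\sum_ie_v(t_i)-m\delta-(m-|I(w)|)c_0\\
-(1+o(1))\sum_i\beta_{n_i}(w)-m(C+2)\kappa-o(1).
\end{multline*}
We integrate this over the places above $S$ and use $\cM_0$ at the other places. We have $\hh(G)=\hh(N)-\alpha(\bar N)+\delta|\xi|^2$, and $\kappa$ is arbitrary. Proposition~\ref{aux} therefore yields
\[
\frac1m\sum_i\Bigl(\alpha(\bar N)+\sum_vp_ve_v(t_i)\Bigr)\le\hh_\rho+\delta\Bigl(|\xi|^2+\sum_vp_v\Bigr)+o(1).
\]
Compare with (1), and let $\delta$ tend to $0$.
\end{proof}

\subsection{The subspace theorem}

\begin{situ}\label{final}
Let $\pi:Y\to A$ be a surjective morphism from a projective variety, and let $h\ge1$ be an ample height on $Y$. Let $N$ be a line bundle on $Y$ and $\cV\subset\pi_*N$ a coherent subsheaf of rank $r\ge1$.

Let $S$ be a finite set of places of a number field. For $v\in S$ and $1\le j\le r$, let $E_{v,j}$ be a line bundle on $A$ and $\sigma_{v,j}$ a section of $\cV\otimes E_{v,j}$. For each $v$, we assume that these $r$ sections are linearly independent at the generic point of $A$. Let $D_{v,j}$ be the divisor on $Y$ of $\sigma_{v,j}$, viewed as a section of $N+E_{v,j}$.
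\end{situ}

\begin{theo}\label{main}
Let $\Gamma\subset A(\Qb)$ be a subgroup of finite rank, and let $\eps>0$. There are a proper closed subset $Z\subset Y$ and a constant $c$ such that every $y\in(Y\setminus Z)(\Qb)$ satisfies
\[
\sum_{v\in S}\sum_{j=1}^r\lambda_{D_{v,j},v}(y)+h_{\det\cV}(\pi y)
\le r\,h_N(y)+\eps h(y)+c\bigl(1+d_\Gamma(\pi y)\bigr).
\]
\end{theo}

\begin{proof}
Suppose not. Enumerate the proper closed subsets of $Y$, which form a countable set. Choose $y_n$ outside the first $n$ of them and outside the $D_{v,j}$, violating the inequality with $c=n$. Put $T_n=h(y_n)$ and $x_n=\pi(y_n)$.

All the heights and local terms are $O(T_n)$, so $n(1+d_\Gamma(x_n))\ll T_n$. Thus $T_n\to\infty$, and $x_n/\sqrt{T_n}$ is within $o(1)$ of a bounded subset of the finite-dimensional space $\Gamma\otimes\R$. It converges along $\cU$, and we are in Situation~\ref{sit}. By construction, $y$ and $x$ are generic points of $Y$ and $A$ over $\Qb$.

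Put $c_{v,j}=\lim T_n^{-1}\min_{w\in\Omega_v}\lambda_{D_{v,j},w}(y_n)\ge0$. Our assumption gives
\[
\sum_vp_v\sum_jc_{v,j}+\hh(\det\cV)\ge r\,\hh(N)+\eps . \tag{3}
\]

By Proposition~\ref{coset}, the image of $x$ in $A/B$ is a $k$-point. It is generic over $\Qb$, so it embeds $k_0=\Qb(A/B)$ in $k$. The locus $X$ is obtained from the generic fibre of $A\to A/B$ by extending scalars from $k_0$ to $k$. In particular $X\to A$ is flat and dominant, and $\cV|_X$ is torsion-free. Filter it at $v$ by giving $\sigma_{v,j}$ the weight $c_{v,j}$. Then (3) says that $\mu(\cV|_X)>\hh(N)$.

The group $\operatorname{Aut}(k/k_0)$ acts on $X$ and on this filtered sheaf. It preserves $\alpha$, because $\NS(X)_\Q$ comes from $A$. So it preserves the subsheaf given by Theorem~\ref{slopes}. Its field of invariants in $R$ is $\Qb(A)$. That subsheaf is therefore of the form $\cV_1|_X$, for a nonzero saturated subsheaf $\cV_1\subset\cV$.

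Choose $a$ such that $\cV_1\otimes L^{\otimes a}$ is generated by nonzero global sections $\sigma_0,\dots,\sigma_l$. These are sections of $N+aL$, and none of them vanishes at the generic point $y$. Scale the metric so that $\|\sigma_j\|_w\le1$ for all $j$ and $w$. Put
\begin{gather*}
\cE=(\cV_1\otimes L^{\otimes a})|_X,\qquad \phi(f)=f(y)/\sigma_0(y),\\
y_j=\phi(\sigma_j),\qquad \rho_n(w)=\|\sigma_0(y_n)\|_w^{-1}.
\end{gather*}

These data satisfy the conditions of~\ref{filt}. Indeed, an element of weight at least $c$ at $v$ is an $R$-linear combination of the $\sigma_{v,j}\otimes\tau_j$ with $c_{v,j}\ge c$, where $\tau_j$ is a nonzero rational section of $aL-E_{v,j}$. The required bound then follows from the definition of $c_{v,j}$, Proposition~\ref{prox} and Remark~\ref{metric}.

We have $\hh_\rho=\hh(N)+a|\xi|^2$. Proposition~\ref{slope} gives
\[
\mu(\cV|_X)+a|\xi|^2\le\mu_{\min}(\cE)\le\hh(N)+a|\xi|^2,
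\]
which is a contradiction.
\end{proof}

\begin{rema}
The minimum in the definition of $\lambda_{D,v}$ cannot be replaced by a mean in $(**)$, even for $A=0$ and $Y=\P^1$. The roots of $y(y-1)(y-n)=1$ have unbounded height, and they are integral with respect to $\{0,1,\infty\}$.
\end{rema}

\subsection{Examples}\label{examples}

Fix $\Gamma$ of finite rank. We write $f\preceq f'$ if, for every $\eps>0$, there is $c$ such that $f\le f'+\eps h+c(1+d_\Gamma\circ\pi)$ at all algebraic points outside a proper closed subset.

\begin{exem}[Divisors of the base]\label{base}
Take $Y=A$ and $N=\cV=\cO_A$. For every effective divisor $E$ on $A$ we get $\lambda_{E,v}\preceq0$. For rational points this is Faltings's approximation theorem \cite{F91}.
\end{exem}

We turn to projective bundles. If $Y=\P(\cV)$, with $\cV$ locally free of rank $r$ and $N=\cO(1)$, then $\omega_Y=-rN+\det\pi_*N$. Only this formula and the generic fibre play a role.

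\begin{coro}\label{bundle}
Let $Y$ be smooth and projective, and let $\pi:Y\to A$ be surjective. Suppose that the generic fibre of $(Y,N)$ is $(\P^{r-1},\cO(1))$ and that $\omega_Y=-rN+\det\pi_*N$. Let $D_1,\dots,D_q$ be effective divisors. Suppose that those which dominate $A$ cut out hyperplanes in general position on the generic fibre. Then $(**)$ holds, that is,
\[
\sum_{v\in S}\sum_j\lambda_{D_j,v}+h_{\omega_Y}\preceq0 .
\]
\end{coro}

\begin{proof}
If $D_j$ dominates $A$, then $\pi_*(N-D_j)$ has rank one. A nonzero section of a twist of this sheaf gives a section of a twist of $\cV=\pi_*N$ whose divisor contains $D_j$. Any set of at most $r$ of these sections is generically independent, and can be completed to a system as in~\ref{final}.

The intersection of any $r$ dominant divisors $D_j$ does not dominate $A$. Choose an effective divisor $E$ on $A$ whose pull-back contains, as subschemes, all these intersections and all the non-dominant $D_j$.

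Given $y$ and $v$, keep the $r$ dominant divisors for which $\lambda_{D_j,v}(y)$ is largest, or all of them if there are fewer. Each remaining term is at most $\lambda_{E,v}(\pi y)+O(1)$, and is covered by Example~\ref{base}. Apply Theorem~\ref{main} to each of the finitely many possible selections.
\end{proof}

Let $C$ be a smooth projective curve of genus $g\ge1$, embedded in its Jacobian $A$, and let $L$ be a multiple of a symmetric theta divisor. Let $\pi:C^{(d)}\to A$ be the sum map. For $Q\in C$, let $X_Q\subset C^{(d)}$ be the set of divisors containing $Q$.

\begin{coro}[Symmetric powers]
For every $d\ge1$ and all distinct points $Q_1,\dots,Q_q$ of $C$, the inequality $(**)$ holds on $Y=C^{(d)}$ with $D_j=X_{Q_j}$. In particular,
\[
|P_1+\dots+P_d|^2\preceq\frac{d-g+1}{g}\bigl(|P_1|^2+\dots+|P_d|^2\bigr).
\]
\end{coro}

\begin{proof}
Suppose first that $d>g$. Put $r=d-g+1$ and $N=\cO(X_Q)$ for some $Q$. Special divisors are contained in canonical divisors, so they form a set of dimension at most $g-1$. This set has codimension at least two in $Y$. Its image has codimension at least two in $A$, since the fibres have positive dimension. Outside these sets $Y$ is the projective bundle $\P(\pi_*N)$. Hence $\omega_Y=-rN+\det\pi_*N$. The $X_{Q_j}$ are in general position on the generic fibre, because a general line bundle of degree $g-1$ has no section. So Corollary~\ref{bundle} applies.

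If $d=g$, then $\pi$ is birational and $\omega_Y$ is an effective exceptional divisor. The same corollary applies with $r=1$ and $N=-\omega_Y$.

If $d<g$, we show that $h\preceq0$, which implies the assertion. Otherwise we obtain, as in the proof of Theorem~\ref{main}, a point $y$ which is generic over $\Qb$, with $T_n=h(y_n)$. By Proposition~\ref{coset} we have $x+B\subset\pi(Y)$, so $B$ stabilizes $\pi(Y)$. It then stabilizes the theta divisor, so $B=0$ and $x\in A(k)$. As $\pi$ is generically finite onto its image, $y$ is a $k$-point. This contradicts $h(y_n)=T_n$.

For the last formula, let $\theta$ be the class of the theta divisor. Then $\omega_Y$ is numerically equivalent to $\pi^*\theta-(d-g+1)X_Q$, see \cite{Ma}. Moreover $\theta$ has degree $g$ on $C$, and numerically equivalent bundles have the same height up to $\eps h+O(1)$.
\end{proof}

\begin{rema}
The term $d_\Gamma$ is needed. The curves $\{P_1+\dots+P_{d-1}+P:P\in C\}$ cover $C^{(d)}$, and $\omega_Y$ has degree $2g-1-d$ on them. For $d\le2g-2$ and small $\eps$, the inequality $h_{\omega_Y}\le\eps h+O(1)$ thus fails on a Zariski dense set of algebraic points.
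\end{rema}

\begin{exem}[Bundles associated with a torsor]
Let $H$ be a connected linear algebraic group without nontrivial characters, acting on a smooth projective variety $V$. Let $D_V$ be a reduced $H$-stable divisor such that $-a(\omega_V+D_V)$ has a nonzero section for some $a\ge1$. An $H$-torsor on $A$ gives a fibre bundle $\pi:Y\to A$ with fibre $V$, and a divisor $D$ on $Y$.

The bundle $N=-a(\omega_Y+D)$ is obtained by twisting $-a(\omega_V+D_V)$, and $\pi_*N$ is the vector bundle associated with the representation $H^0(V,-a(\omega_V+D_V))$. This is \cite[2.1.8, 2.1.9]{CT} for torsors which are locally trivial in the Zariski topology, and follows by descent in general. So $\det\pi_*N$ is trivial, and Theorem~\ref{main} with $S=\emptyset$ gives
\[
h_{\omega_Y+D}\preceq0 .
\]
This implies $(**)$. It covers all flag bundles, and all bundles of wonderful compactifications of adjoint groups with their boundary.
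\end{exem}

\begin{exem}[Arbitrary fibres]
Let $\pi:Y\to A$ be surjective, with generic fibre $Y_\eta$ of dimension $d$, and let $N$ be relatively ample. Let $\bar N$ be a $\Q$-line bundle of class $\pi_*(N^{d+1})/((d+1)\,N^d\cdot Y_\eta)$. For each $v\in S$, let $D_v$ be an effective Cartier divisor dominating $A$. As in \cite{RV20}, put
\[
\beta_v=\liminf_{t\to\infty}\frac{\sum_{j\ge1}h^0(Y_\eta,tN-jD_v)}{t\,h^0(Y_\eta,tN)}.
\]
Apply Theorem~\ref{main} to $\cV=\pi_*(tN)$ for large $t$, with bases adapted to the order of vanishing along $D_v$. Dividing by $t\operatorname{rk}\cV$, we obtain
\[
\sum_{v\in S}\beta_v\,\lambda_{D_v,v}+h_{\bar N}\circ\pi\preceq h_N .
\]
\end{exem}

\end{document}
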